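\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{A short proof of the almost reducibility conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary, self-contained proof that a subcritical analytic one-frequency $SL(2,\R)$ cocycle is almost reducible on every strip narrower than its subcritical strip. This contains Ge's theorem on Schr\"odinger cocycles with trigonometric polynomial potentials and $\beta(\alpha)=0$. The Green's function estimates of the duality approach are replaced by a dimension count, and one argument covers all irrational frequencies.
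\end{abstract}

\maketitle

\section{Introduction}
A real analytic potential $V$ on $\T=\R/\Z$, a frequency $\alpha\in\R\setminus\Q$ and a phase $x\in\T$ define the Schr\"odinger operator
$$
(H_{V,\alpha,x}\psi)_n=\psi_{n+1}+\psi_{n-1}+V(x+n\alpha)\psi_n,\qquad n\in\Z.
$$
Its eigenvalue equation at energy $E\in\R$ is governed by the cocycle $(\alpha,A_E)$, where
$$
A_E(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}.
$$
For any $A\in C^\omega(\T,SL(2,\R))$, put $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$. Whenever $A$ is holomorphic near the strip $|\Im z|\le|\e|$, it has a complexified Lyapunov exponent
$$
L_\e(A)=\lim_{n\to\infty}\frac1n\int_\T\ln\|A_n(x+i\e)\|\,dx.
$$
Avila's global theory \cite{Aglobal} uses this function of $\e$ to divide the spectrum into subcritical, critical and supercritical energies. A cocycle is almost reducible if conjugacies analytic on a fixed strip bring it arbitrarily close to a constant. The study of the subcritical regime rests on the following statement, proposed by Avila and Jitomirskaya \cite{AJ}.

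\medskip
\noindent{\bf Almost reducibility conjecture (ARC):} Every subcritical cocycle is almost reducible.
\medskip

One of its applications is the solution of the non-critical Dry Ten Martini Problem \cite{AYZ}. Its proofs have been divided according to the value of
$$
\beta(\alpha)=\limsup_{k\to\infty}\frac{-\ln\|k\alpha\|_{\R/\Z}}{k}.
$$
Small potentials with Diophantine frequencies were treated in \cite{AJ} by Aubry duality. Avila proved the conjecture in full, by separate arguments for $\beta(\alpha)>0$ \cite{ALiou} and for $\beta(\alpha)=0$ \cite{AKAM}. The second argument estimates the angle between the invariant directions of a complex perturbation of the cocycle. It uses results of global theory, a continuity estimate of Bourgain and Jitomirskaya \cite{BJ}, and a Brownian motion argument.

Ge \cite{Ge} gave a proof by duality for Schr\"odinger cocycles with trigonometric polynomial potentials and $\beta(\alpha)=0$, valid on every strip inside the subcritical one. It uses quantitative global theory to show that the dual Lyapunov exponents are positive. It then bounds the numerator and the denominator of the dual Green's function, and obtains almost localization from a block resolvent expansion. Han and Schlag \cite{HS} also gave a proof by duality for trigonometric polynomial potentials. The recent preprint \cite{IM} characterizes almost reducibility of matrix cocycles by almost conformal Hermitian metrics. We have not seen its full text, so we make no comparison with its proofs.

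The purpose of this paper is to give a proof that uses none of these tools.

\begin{Definition}
The cocycle $(\alpha,A)$ is \emph{subcritical} if $L_\e(A)=0$ for all small $|\e|$. Its \emph{subcritical radius} is $h(A)=\sup\{\e>0:L_\e(A)=0\}$.
\end{Definition}

\begin{Theorem}\label{main}
Let $\alpha\in\R\setminus\Q$ and $A\in C^\omega(\T,SL(2,\R))$, and let $(\alpha,A)$ be subcritical. For every $0<r<h(A)$ there are $B_n\in C^\omega_r(\T,PSL(2,\R))$ and $R\in SO(2,\R)$ such that\footnote{We write $\|F\|_r=\sup_{|\Im z|<r}\|F(z)\|$. An element of $C^\omega_r(\T,PSL(2,\R))$ is a bounded holomorphic map $B:\{|\Im z|<r\}\to SL(2,\C)$, real on $\R$, with $B(z+1)=\pm B(z)$.}
$$
\|B_n(\cdot+\alpha)^{-1}A(\cdot)B_n(\cdot)-R\|_r\to0.
$$
\end{Theorem}

\begin{Remark}
The main theorem of \cite{Ge} is the case where $A=A_E$, $V$ is a trigonometric polynomial and $\beta(\alpha)=0$. These restrictions would not shorten our proof.
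\end{Remark}

We keep the plan of \cite{AJ,Aac,Ge}: take a bounded solution of the dual equation, show that it is almost localized, truncate it, and build a real conjugacy from the truncation and its complex conjugate. The main new step is Proposition \ref{peaks}. There a dimension count gives a polynomial in the transfer operator that almost annihilates a test function. Each peak of the dual solution forces this polynomial to be small along a piece of an orbit of the rotation, so Lagrange interpolation bounds the number of well separated peaks. A second simplification is an explicit formula, in Lemma \ref{bloch}, that replaces the corona-type lemma used in \cite{Aac,Ge}.

Playing a polynomial against interpolation on pieces of orbits is Jitomirskaya's idea \cite{J}; her polynomial is a finite-volume determinant. Producing an auxiliary polynomial by counting dimensions is the classical device of Thue and Siegel.

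\section{Preliminaries}

\subsection{Notation}
Fix $\alpha$, $A$ and $r$ as in Theorem \ref{main}. Choose $r<r_1<r_2$ with $L_{r_2}(A)=0$, and put
$$
a=2\pi r_1,\qquad b=2\pi r_2.
$$
We write $e(x)=e^{2\pi ix}$, $e_k(z)=e(kz)$ and $F^+=F(\cdot+\alpha)$. Vectors carry the Euclidean norm. Intervals of indices are intervals in $\Z$. The Fourier coefficients of a $1$-periodic holomorphic function satisfy
\begin{equation}\label{fourier}
\|\widehat F(k)\|\le\|F\|_\rho\,e^{-2\pi\rho|k|}.
\end{equation}
Terms $o(Q)$ and $o(N)$ are uniform in the indices, intervals and points that occur in the estimate.

\subsection{Cocycles and subexponential growth}
Put $A_0=I$ and $A_{-n}=A_n(\cdot-n\alpha)^{-1}$. The next lemma is standard; see \cite{F}.

\begin{Lemma}\label{growth}
As $Q\to\infty$,
\begin{align}
\|A_n\|_{r_2}&\le e^{o(Q)}\qquad\text{for }|n|\le Q,\label{subexp}\\
\prod_{k\in I}|w-e(k\alpha)|&\le e^{o(Q)}\qquad\text{for $|w|=1$ and intervals $I$ with }\#I\le Q.\label{upper}
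\end{align}
\end{Lemma}
\begin{proof}
Let $M(x)$ be either $A(x+ir_2)$ or the scalar $1-e(x)$, and let $M_n$ be its iterates over $\alpha$. In both cases $\frac1n\int_\T\ln\|M_n\|\to0$. Given $\delta>0$, choose $n$ and then $t>0$ so that the continuous function $\varphi=\ln(t+\|M_n\|)$ has integral less than $\delta n$. The Birkhoff averages of $\varphi$ under the rotation by $n\alpha$ converge uniformly, so $\sup_\T\|M_{jn}\|\le e^{\delta jn}$ for large $j$. Hence $\sup_\T\|M_k\|\le C_\delta e^{\delta k}$ for all $k\ge0$. This gives \eqref{upper}. It also gives \eqref{subexp}, by the symmetry $A(\bar z)=\overline{A(z)}$, the maximum principle, and $\|A_n^{-1}\|=\|A_n\|$.
\end{proof}

Subcriticality will be used only through \eqref{subexp}.

\subsection{Rational approximation and interpolation}
Define the nonincreasing function
$$
\sigma(Q)=\min_I\prod_{k\in I}|1-e(k\alpha)|\in(0,1],
$$
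where $I$ runs over the subintervals of $[1,Q]$, including the empty one.

\begin{Lemma}\label{scales}
There is an infinite set $\mathcal Q\subset\N$ along which $\sigma(Q)\ge e^{-o(Q)}$.
\end{Lemma}
\begin{proof}
Take $Q=\lfloor q/2\rfloor$, where $p/q$ runs over the reduced fractions with $q\ge2$ and $|\alpha-p/q|<q^{-2}$. The map $k\mapsto j=q\|kp/q\|_{\R/\Z}$ permutes $[1,Q]$, and $\|k\alpha\|_{\R/\Z}\ge(j-\frac12)/q$. Therefore
$$
\prod_{k=1}^Q|1-e(k\alpha)|\ge\Pi:=\prod_{j=1}^Q\Big|1-e\Big(\frac{j-1/2}{q}\Big)\Big|.
$$
The points $e((j-\frac12)/q)$ in this product are the roots of $w^q+1$ in the open upper half-plane. Evaluating $w^q+1$ at $w=1$ gives $\Pi^2=2$ for even $q$ and $\Pi^2=1$ for odd $q$. So the product over $[1,Q]$ is at least $1$. The complement of $I$ in $[1,Q]$ consists of at most two intervals, which contribute at most $e^{o(Q)}$ by \eqref{upper}.
\end{proof}

Let $J\subset\Z$ have diameter at most $Q$ and be a union of $s$ disjoint intervals, with $s$ fixed. For $j\in J$, the set $J\setminus\{j\}$ is a union of at most $s+1$ disjoint intervals. By \eqref{upper} and the definition of $\sigma$, the Lagrange polynomials of the nodes $e(j\alpha)$, $j\in J$, satisfy
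\begin{equation}\label{lagrange}
\Lambda_j(w)=\prod_{k\in J\setminus\{j\}}\frac{w-e(k\alpha)}{e(j\alpha)-e(k\alpha)},\qquad
\max_{|w|=1}|\Lambda_j(w)|\le e^{o(Q)}\sigma(Q)^{-s-1}.
\end{equation}

\subsection{Aubry duality}
We identify a sequence $u\in\ell^\infty(\Z,\C^2)$ of column vectors with the distribution $\sum_ku_ke_k$ on $\T$. It can be translated, and multiplied by an analytic matrix or row vector $F$:
$$
\widehat{u^+}(j)=e(j\alpha)u_j,\qquad\widehat{Fu}(j)=\sum_k\widehat F(k)u_{j-k}.
$$
The dual equation is $Au=\lambda u^+$. As in \cite{AJ}, it has a bounded solution for a suitable $\lambda$.

\begin{Lemma}\label{dual}
There are $\lambda=e(\theta)$ with $\theta\in\R$, and $u\in\ell^\infty(\Z,\C^2)$, such that
$$
Au=\lambda u^+,\qquad\|u_k\|\le\|u_0\|=1\quad\text{for all }k\in\Z.
$$
\end{Lemma}
\begin{proof}
The operator $\mathcal Lv=(Av)(\cdot-\alpha)$ on $\ell^\infty(\Z,\C^2)$ is invertible, and $\mathcal L^nv=(A_nv)(\cdot-n\alpha)$ for $n\in\Z$. By \eqref{fourier} and \eqref{subexp}, $\|\mathcal L^n\|\le e^{o(|n|)}$, so the spectrum of $\mathcal L$ lies on the unit circle. Pick $\mu$ in the spectrum. It is a boundary point of the spectrum, so there are unit vectors $v^{(n)}$ with $(\mathcal L-\mu)v^{(n)}\to0$. Choose $k_n$ with $\|v^{(n)}_{k_n}\|\to1$, and put $u^{(n)}=e_{-k_n}v^{(n)}$ and $\lambda_n=\mu e(k_n\alpha)$. Since $\mathcal L(e_{-k}v)=e(k\alpha)e_{-k}\mathcal Lv$, we have $(\mathcal L-\lambda_n)u^{(n)}\to0$. Along a subsequence, $\lambda_n\to\lambda$ and $u^{(n)}\to u$ coefficientwise. Then $\|u_k\|\le\|u_0\|=1$, and $\mathcal Lu=\lambda u$ by dominated convergence.
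\end{proof}

We fix such $\lambda$ and $u$ for the rest of the paper.

\section{Upper bound on the number of peaks}

\begin{Definition}
An integer $x$ is a \emph{peak} if $\|u_y\|\le\|u_x\|e^{a|y-x|}$ for all $y\in\Z$.
\end{Definition}

Note that $u_x\ne0$ at a peak. Fix an integer $m$ with $m(b-a)\ge a+b+1$, and put $s=4m$. It is essential below that $s$ does not depend on $\eta$.

\begin{Proposition}\label{peaks}
Let $0<\eta\le\frac14$. If $Q\in\mathcal Q$ is large enough, then $[-Q/4,Q/4]$ does not contain $s$ peaks at mutual distances at least $l=\lfloor\eta Q\rfloor$.
\end{Proposition}
\begin{proof}
Suppose that $x_1,\dots,x_s$ are such peaks. The intervals $J_\nu=[x_\nu,x_\nu+l-1]$ are disjoint. Their union $J$ has diameter less than $Q$, and $\#J=sl\le Q$.

\smallskip
\emph{Step 1: a test function.} There is a row vector $f=\sum_{k=0}^{l-1}f_ke_k$, with $f_k\in[0,1]^2$, such that
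\begin{equation}\label{test}
|\widehat{fu}(j)|\ge\frac{\|u_{x_\nu}\|}{3Q}\qquad\text{for all $\nu$ and all }j\in J_\nu.
\end{equation}
Indeed, choose the $2l$ entries independently and uniformly in $[0,1]$. For $j\in J_\nu$, the sum $\widehat{fu}(j)=\sum_kf_ku_{j-k}$ contains the term $f_{j-x_\nu}u_{x_\nu}$. So one of the entries has a coefficient of modulus at least $\|u_{x_\nu}\|/\sqrt2$. Conditioning on the other entries, we see that \eqref{test} fails at $j$ with probability at most $2\sqrt2/(3Q)$. These probabilities add up to less than $1$.

\smallskip
\emph{Step 2: the dimension count.} Let $T$ act on analytic row vectors by $TF=F^+A$, so that $T^nf=f(\cdot+n\alpha)A_n$. We look for a polynomial $P$ of degree less than $sl$ such that $g=P(T)f$ satisfies
\begin{equation}\label{vanish}
\widehat g(k)=0\qquad\text{for }|k|<ml.
\end{equation}
These are $4ml-2$ homogeneous linear equations in $4ml$ unknowns, so there is a solution with $\max_{|w|=1}|P(w)|=1$. The coefficients of $P$ have modulus at most $1$, and $\|f\|_{r_2}\le2le^{bl}$. Hence \eqref{subexp} and \eqref{fourier} give
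\begin{equation}\label{tail}
\|\widehat g(k)\|\le e^{bl-b|k|+o(Q)}\qquad\text{for all }k.
\end{equation}

\smallskip
\emph{Step 3: interpolation.} For every analytic row vector $F$ we have $(TF)u=F^+Au=\lambda(Fu)^+$. So applying $T$ to $F$ multiplies $\widehat{Fu}(j)$ by $\lambda e(j\alpha)$, and therefore
\begin{equation}\label{key}
\widehat{gu}(j)=P(\lambda e(j\alpha))\,\widehat{fu}(j).
\end{equation}
Let $j\in J_\nu$. Since $x_\nu$ is a peak, $\|u_{j-k}\|\le\|u_{x_\nu}\|e^{al+a|k|}$. By \eqref{vanish}, \eqref{tail} and the choice of $m$,
$$
|\widehat{gu}(j)|\le\|u_{x_\nu}\|\,e^{(a+b)l+o(Q)}\sum_{|k|\ge ml}e^{-(b-a)|k|}\le\|u_{x_\nu}\|\,e^{-l+o(Q)}.
$$
With \eqref{test} and \eqref{key}, this yields $|P(\lambda e(j\alpha))|\le e^{-l+o(Q)}$ for every $j\in J$. As $\deg P<\#J$,
$$
P(\lambda w)=\sum_{j\in J}P(\lambda e(j\alpha))\Lambda_j(w).
$$
Take the maximum over $|w|=1$ and use \eqref{lagrange} and Lemma \ref{scales}. We obtain $1\le e^{-\eta Q+o(Q)}$, which is false for large $Q$.
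\end{proof}

\section{Almost localization}

\subsection{Statement of the result}
In \cite{AJ,Ge}, decay is proved between any two consecutive resonances of $\theta$. We need it only along one sequence of scales, so we do not have to locate the resonances.

\begin{Theorem}\label{loc}
There is a sequence of integers $N\to\infty$ along which
$$
\sigma(2N)\ge e^{-o(N)}\qquad\text{and}\qquad\|u_k\|\le e^{-a|k|+o(N)}\quad\text{for }|k|\le N.
$$
\end{Theorem}

\subsection{Proof of Theorem \ref{loc}}
We first show that $u$ decays away from its peaks, by the maximization used in Ekeland's variational principle \cite{E}. Given $k$, let $x$ maximize $\|u_x\|e^{-a|x-k|}$. The maximum is attained because $u$ is bounded and nonzero. For every $y$,
$$
\|u_y\|\le\|u_x\|e^{a(|y-k|-|x-k|)}\le\|u_x\|e^{a|y-x|}.
$$
So $x$ is a peak, and the first inequality with $y=k$ shows that
\begin{equation}\label{envelope}
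\|u_k\|\le e^{-a|x-k|}\qquad\text{for some peak }x.
\end{equation}

Fix an integer $K\ge1$ and put $\eta=\frac14(2K+1)^{-s}$. Take $Q\in\mathcal Q$ so large that Proposition \ref{peaks} applies, $l=\lfloor\eta Q\rfloor\ge1$, and $\sigma(Q)\ge e^{-l}$. Let $n_\nu=(2K+1)^\nu l$. The $s$ sets
$$
\{x\in\Z:n_\nu<|x|\le2Kn_\nu\},\qquad0\le\nu<s,
$$
lie in $[-Q/4,Q/4]$ and are at mutual distances at least $l$. So one of them contains no peak. For that $\nu$, put $N=Kn_\nu$.

Every peak $x$ now satisfies $|x|\le N/K$ or $|x|>2N$. In both cases $|x-k|\ge|k|-N/K$ whenever $|k|\le N$. By \eqref{envelope},
$$
\|u_k\|\le e^{-a|k|+aN/K}\qquad\text{for }|k|\le N.
$$
Moreover, $\sigma(2N)\ge\sigma(Q)\ge e^{-l}\ge e^{-N/K}$ and $N\ge K$. Letting $K\to\infty$ gives the required sequence. \qed

\section{Almost reducibility}

\subsection{Conventions}
From now on $N$ runs along the sequence of Theorem \ref{loc}, or a subsequence, and is large. The functions and numbers constructed below depend on $N$. We call $F$ \emph{tame} if it is holomorphic on $|\Im z|<r_1$ and $\|F\|_{r_1}\le e^{o(N)}$. We write
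$$
F\approx G\quad\text{if there is $c>0$ such that }\|F-G\|_r\le e^{-cN}\text{ for all large }N.
$$
Let $F^*(z)=\overline{F(\bar z)}$, entrywise and without transposition, and call $F$ \emph{real} if $F^*=F$.

Sums and products of tame functions are tame. Real translations and $F\mapsto F^*$ preserve both tameness and $\approx$. A relation $F\approx G$ may be multiplied by any factor of size at most $e^{o(N)}$ on $|\Im z|<r$. Finally, \eqref{fourier} and $r<r_1$ give
\begin{equation}\label{trunc}
F\approx\sum_{|k|\le N/3}\widehat F(k)e_k\qquad\text{for every tame $1$-periodic }F.
\end{equation}

\begin{Lemma}\label{scalar}
Let $\phi$ be a tame $1$-periodic scalar function with $\phi^+\approx\mu\phi$, where $|\mu|=1$. Let $k$ minimize $|e(k\alpha)-\mu|$ over $|k|\le N/3$. Then $\phi\approx\widehat\phi(k)e_k$.
\end{Lemma}
\begin{proof}
If $|j|\le N/3$ and $j\ne k$, then $2|e(j\alpha)-\mu|\ge|e(j\alpha)-e(k\alpha)|\ge\sigma(2N)\ge e^{-o(N)}$. Applying \eqref{fourier} to $\phi^+-\mu\phi$, we get $\|\widehat\phi(j)e_j\|_r\le e^{o(N)}\|\phi^+-\mu\phi\|_r$. Sum over these $j$ and use \eqref{trunc}.
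\end{proof}

\subsection{A complex almost invariant section}

\begin{Lemma}\label{bloch}
There are a column vector $U$ and a row vector $W$, both tame and $1$-periodic, such that
$$
AU\approx\lambda U^+,\qquad WU\approx1.
$$
\end{Lemma}
\begin{proof}
By Theorem \ref{loc}, $U=\sum_{|k|\le N}u_ke_k$ is tame. Hence so is $G=AU-\lambda U^+$. For $|k|\le N/3$, the equation $Au=\lambda u^+$ gives
$$
\|\widehat G(k)\|=\Big\|\sum_{|j|>N}\widehat A(k-j)u_j\Big\|\le Ce^{-2bN/3},
$$
while $\|e_k\|_r\le e^{bN/3}$. By \eqref{trunc}, $G\approx0$.

Let $\Lambda_0(w)=\sum_{n=0}^{2N}c_nw^n$ be the polynomial \eqref{lagrange} for $J=[-N,N]$ and $j=0$. Since $\sigma(2N)\ge e^{-o(N)}$, we have $|c_n|\le e^{o(N)}$. For every $z$,
\begin{equation}\label{mean}
\sum_{n=0}^{2N}c_nU(z+n\alpha)=\sum_{|k|\le N}\Lambda_0(e(k\alpha))u_ke_k(z)=u_0.
\end{equation}
On the other hand, telescoping gives
$$
A_nU-\lambda^nU(\cdot+n\alpha)=\sum_{j=0}^{n-1}\lambda^jA_{n-1-j}(\cdot+(j+1)\alpha)\,G(\cdot+j\alpha).
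$$
By \eqref{subexp}, the right side is at most $e^{o(N)}\|G\|_r$ on $|\Im z|<r$, uniformly in $0\le n\le2N$. Put
$$
W=\overline{u_0}^{\,T}\sum_{n=0}^{2N}c_n\lambda^{-n}A_n.
$$
Then $W$ is tame by \eqref{subexp}, and \eqref{mean} gives $WU\approx\|u_0\|^2=1$.
\end{proof}

\begin{Remark}
In \cite{Aac,Ge}, interpolation along an orbit gives a lower bound for $\|U(z)\|$, and a corona-type lemma then completes $U$ to a matrix. Keeping the interpolation as the identity \eqref{mean} makes that second step unnecessary.
\end{Remark}

\subsection{A real almost invariant section}
For a row $W=(w_1,w_2)$, let $W^\perp$ be the column $(-w_2,w_1)^T$. For any columns $U$ and $Z$,
\begin{equation}\label{cramer}
\det(U,W^\perp)=WU,\qquad(WU)Z-(WZ)U=\det(U,Z)\,W^\perp.
\end{equation}

\begin{Lemma}\label{real}
Let $U,W$ be as in Lemma \ref{bloch}, and suppose that $\det(U,U^*)\approx0$. Along a subsequence, there are a real tame column $X$ and a real tame row $Y$, both $1$-periodic or both $1$-antiperiodic, such that
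$$
AX\approx\pm X^+\quad\text{with a fixed sign},\qquad YX\approx1.
$$
\end{Lemma}
\begin{proof}
The function $\phi=WU^*$ is tame, and $U^*\approx\phi U$ by \eqref{cramer}. Since $A$ is real,
$$
\bar\lambda\phi^+U^+\approx\bar\lambda(U^*)^+\approx AU^*\approx\phi AU\approx\lambda\phi U^+,\qquad U\approx\phi^*U^*\approx\phi^*\phi U.
$$
Multiplying on the left by $W^+$ and by $W$ respectively, we get
$$
\phi^+\approx\lambda^2\phi,\qquad\phi^*\phi\approx1.
$$
By Lemma \ref{scalar}, $\phi\approx\gamma e_k$ for some $k$, where $\gamma=\widehat\phi(k)$. By \eqref{fourier}, $|\gamma|e^{a|k|}\le e^{o(N)}$. The second relation now gives $|\gamma|^2\approx1$, and hence $k=o(N)$. The first then gives $e(k\alpha)\approx\lambda^2$. So along a subsequence, $\lambda e^{-\pi ik\alpha}\approx\pm1$ with a fixed sign.

Let $\psi(z)=\kappa e^{\pi ikz}$, where $\kappa^2=\gamma/|\gamma|$. Then $\psi$ and $\psi^*=\psi^{-1}$ are tame, and $\psi^2\approx\phi$. Consequently,
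$$
(\psi U)^*\approx\psi^{-1}\phi U\approx\psi U,\qquad A(\psi U)\approx\lambda e^{-\pi ik\alpha}(\psi U)^+\approx\pm(\psi U)^+.
$$
Put
$$
X=\tfrac12\big(\psi U+(\psi U)^*\big),\qquad Y=\tfrac12\big(\psi^{-1}W+(\psi^{-1}W)^*\big).
$$
Both are real and tame, and both are multiplied by $(-1)^k$ under $z\mapsto z+1$. Since $X\approx\psi U$, we have $AX\approx\pm X^+$ and $\psi^{-1}WX\approx1$. Averaging the last relation with its image under $*$ gives $YX\approx1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $M$ be the matrix with columns $U+U^*$ and $i(U-U^*)$. It is real, tame and $1$-periodic. Since $\lambda=e(\theta)$, Lemma \ref{bloch} gives
\begin{equation}\label{rot}
AM\approx M^+R_\theta,\qquad R_\theta=\begin{pmatrix}\cos2\pi\theta&-\sin2\pi\theta\\\sin2\pi\theta&\cos2\pi\theta\end{pmatrix}.
\end{equation}
Let $\Delta=\det M=-2i\det(U,U^*)$. Taking determinants in \eqref{rot} gives $\Delta^+\approx\Delta$. By Lemma \ref{scalar} with $\mu=1$, we have $\Delta\approx d$, where $d=\widehat\Delta(0)\in\R$. There are two cases.

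\smallskip
\emph{Case I: $d\not\approx0$.} Along a subsequence, $|d|\ge e^{-o(N)}$ and $d$ has constant sign. Changing the signs of $\theta$ and of the second column of $M$ preserves \eqref{rot}, so we may assume $d>0$. Then $\Delta/d\approx1$. So the principal branch of $(\Delta/d)^{-1/2}$ is holomorphic on $|\Im z|<r$, is real, and is $\approx1$. Put
$$
B=d^{-1/2}(\Delta/d)^{-1/2}M.
$$
This matrix is real and $1$-periodic, with $\det B=1$ and $\|B^{\pm1}\|_r\le e^{o(N)}$. Since $B\approx d^{-1/2}M$, \eqref{rot} gives
$$
(B^+)^{-1}AB\approx R_\theta.
$$

\smallskip
\emph{Case II: $d\approx0$.} Then $\det(U,U^*)\approx0$. Take $X,Y$ from Lemma \ref{real}, and let $S$ be the matrix with columns $X$ and $(YX)^{-1}Y^\perp$. By \eqref{cramer}, $\det S=1$. Thus $S\in C^\omega_r(\T,PSL(2,\R))$ and $\|S^{\pm1}\|_r\le e^{o(N)}$. Write
$$
(S^+)^{-1}AS=\pm\begin{pmatrix}\xi_1&\xi_2\\\xi_3&\xi_4\end{pmatrix},
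$$
with the sign of Lemma \ref{real}. All four entries satisfy $\|\xi_j\|_r\le e^{o(N)}$. The relation $AX\approx\pm X^+$ gives $\xi_1\approx1$ and $\xi_3\approx0$. Then $\xi_4\approx1$, because the determinant is $1$.

Choose $c>0$ with $\|\xi_3\|_r\le e^{-cN}$ for large $N$, and put
$$
B=S\begin{pmatrix}e^{cN/4}&0\\0&e^{-cN/4}\end{pmatrix}.
$$
Then
$$
(B^+)^{-1}AB=\pm\begin{pmatrix}\xi_1&e^{-cN/2}\xi_2\\e^{cN/2}\xi_3&\xi_4\end{pmatrix}\approx\pm I.
$$

\smallskip
In both cases $B\in C^\omega_r(\T,PSL(2,\R))$, and $\|B(\cdot+\alpha)^{-1}AB-R\|_r\to0$ along a sequence $N\to\infty$, for a fixed rotation $R$. \qed

\begin{thebibliography}{99}

\bibitem{Aac} A. Avila, \emph{The absolutely continuous spectrum of the almost Mathieu operator}, arXiv:0810.2965.

\bibitem{ALiou} A. Avila, \emph{Almost reducibility and absolute continuity I}, arXiv:1006.0704.

\bibitem{Aglobal} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. \textbf{215} (2015), 1--54.

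\bibitem{AKAM} A. Avila, \emph{KAM, Lyapunov exponents, and the spectral dichotomy for typical one-frequency Schr\"odinger operators}, arXiv:2307.11071.

\bibitem{AJ} A. Avila and S. Jitomirskaya, \emph{Almost localization and almost reducibility}, J. Eur. Math. Soc. \textbf{12} (2010), 93--131.

\bibitem{AYZ} A. Avila, J. You and Q. Zhou, \emph{Dry Ten Martini Problem in the non-critical case}, arXiv:2306.16254.

\bibitem{BJ} J. Bourgain and S. Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. \textbf{108} (2002), 1203--1218.

\bibitem{E} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{F} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997), 797--815.

\bibitem{Ge} L. Ge, \emph{On the almost reducibility conjecture}, arXiv:2306.16376.

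\bibitem{HS} R. Han and W. Schlag, \emph{Non-perturbative localization on the strip and Avila's almost reducibility conjecture}, arXiv:2306.15122.

\bibitem{J} S. Jitomirskaya, \emph{Metal-insulator transition for the almost Mathieu operator}, Ann. of Math. \textbf{150} (1999), 1159--1175.

\bibitem{IM} \emph{Invariant metrics and almost reducibility of analytic matrix cocycles}, preprint, arXiv:2612.42696.

\end{thebibliography}

\end{document}
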